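\documentclass[a4paper,11pt]{memoir}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{define}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title{The Longest Rainbow Cycle in a Complete Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\frontmatter
\maketitle

\begin{abstract}
An edge colored graph is \emph{rainbow} if its edges have pairwise different colors. We prove that, for large $n$, every proper edge coloring of $K_n$ has a rainbow cycle of length at least $n-2$. This is best possible for infinitely many $n$, and it answers a question of Akbari, Etesami, Mahini and Mahmoody for large $n$. The best earlier bound was $n-C$ for an unspecified constant $C$~\cite{BMMP}.

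If the coloring has only $n-1$ colors, we prove that some cycle uses every color exactly once. In particular, every large symmetric Latin square with constant diagonal has a complete transversal.
\end{abstract}

\tableofcontents
\mainmatter

\chapter{Introduction}

\section{Rainbow cycles and paths}

How long a rainbow path or cycle must a properly edge colored $K_n$ contain? Maamoun and Meyniel~\cite{MM} showed that a rainbow Hamiltonian path need not exist. They take the vertex set $\mathbb F_2^k$ and give the edge $xy$ the color $x+y$. Andersen~\cite{And} conjectured that there is always a rainbow path on $n-1$ vertices. Gy\'arf\'as and Mhalla~\cite{GM} found one on $(2n+1)/3$ vertices. Mousset~\cite{Mou}, whose thesis is our starting point, raised this to $(3/4-o(1))n$.

For cycles, the first bounds were $n/2-1$, by Akbari, Etesami, Mahini and Mahmoody~\cite{AEMM}, and $(4/7-o(1))n$, by Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Schelp~\cite{GRSS}. Alon, Pokrovskiy and Sudakov~\cite{APS} obtained $n-O(n^{3/4})$, and Balogh and Molla~\cite{BM} obtained $n-O(\sqrt n\log n)$. Recently, Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} proved Andersen's conjecture for large $n$. They also found rainbow cycles of length $n-C$, for some constant $C$.

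Akbari et al.\ asked whether every proper coloring with the least possible number of colors has a rainbow cycle that misses at most two vertices (see~\cite[Section 6.3]{Survey}). We prove this for all proper colorings of large complete graphs.

\begin{thm}\label{thm:main}
If $n$ is large enough, then every proper edge coloring of $K_n$ has a rainbow cycle of length at least $n-2$.
\end{thm}

The bound is sharp when $n=2^k-2$. To see this, delete two vertices from the coloring of Maamoun and Meyniel. The colors on a cycle sum to zero, and so do all $n+1$ nonzero vectors. Hence the nonzero vectors missing from a rainbow cycle sum to zero. There is at least one of them, so there are at least three.

For even $n$, a proper coloring with $n-1$ colors is a \emph{1-factorization}. Montgomery~\cite[Section 6.3]{Survey} remarks that he knows no optimal coloring without a rainbow cycle of length $n-1$. The main step towards Theorem~\ref{thm:main} shows that large 1-factorizations always have such a cycle, although it leaves no color to spare.

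\begin{thm}\label{thm:fact}
If $n$ is even and large enough, then every 1-factorization of $K_n$ has a cycle that uses each of the $n-1$ colors exactly once.
\end{thm}

\section{Note on Latin squares}

A 1-factorization of $K_n$ is the same thing as a symmetric Latin square of order $n$ with constant diagonal. This link is one of the motivations given in~\cite{Mou}. Orient the cycle of Theorem~\ref{thm:fact}, take the cell $(i,j)$ for each arc $ij$, and add the diagonal cell of the omitted vertex. This gives the following.

\begin{corollary}
Every sufficiently large symmetric Latin square with constant diagonal has a complete transversal.
\end{corollary}

These squares have even order. For general Latin squares of large even order, Montgomery~\cite{RBS} proved that there is a partial transversal with $n-1$ cells, and this cannot be improved.

\section{Structure of the paper}

Chapter 2 reduces the search for a cycle to an equation in a finite abelian group. Chapter 3 solves this equation for 1-factorizations and proves Theorem~\ref{thm:fact}. Chapter 4 treats the other colorings and proves Theorem~\ref{thm:main}. Chapter 5 says what remains open.

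\section{Notation}

\subsection{Numbers}

Throughout, $n$ is large and $L=\exp(\sqrt{\log n})$. Fixed powers of $\log n$ are $L^{o(1)}$, and fixed powers of $L$ are $n^{o(1)}$. The symbol $\tO$ hides a fixed power of $\log n$.

\subsection{Graphs}

We fix a proper edge coloring $c$ of $K_n$, with vertex set $V$ and color set $C$. The members of $X=V\cup C$ are \emph{elements}. We identify an edge $uv$ with the set $\{u,v,c(uv)\}$. Any two elements lie in at most one edge. So forbidding $m$ elements rules out at most $m$ edges through any other element. All our greedy choices rest on this fact.

The words \emph{disjoint} and \emph{avoid} always refer to elements. A \emph{matching} is a set of disjoint edges, so it is rainbow. A \emph{forest} is a rainbow union of vertex-disjoint paths of positive length. A forest \emph{saturates} its colors and the inner vertices of its paths. During a construction, an element is \emph{fresh} if it has not been used or forbidden.

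\subsection{Vectors}

We regard multisets of elements as vectors in $\mathbb Z^X$, and a set of edges as the sum of its edges. We write $|z|$ for the $\ell_1$-norm of $z$. The \emph{charge} is the linear map $\ch$ with value $1$ on vertices and $-2$ on colors. Vectors of charge zero, such as edges, are \emph{balanced}.

For $\Omega\subseteq X$, let $[\Omega]$ be the vector that counts each vertex of $\Omega$ twice and each color once. A rainbow cycle with element set $\Omega$ has vector $[\Omega]$.

\subsection{Quoted results}

Apart from Chernoff's bound, we use three known theorems.
\begin{enumerate}
\item[(Q1)] (Molloy and Reed~\cite{MR}.) Suppose a 3-uniform hypergraph has maximum degree $\Delta$ and any two edges share at most one vertex. Then its edges can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.
\item[(Q2)] (Montgomery~\cite{Trees}.) For large $h$ there is a bipartite graph of maximum degree $O(1)$ with classes $I$ and $J_1\cup J_2$, where $|I|=3h$ and $|J_1|=|J_2|=2h$, such that $I$ can be matched onto $J_1\cup J'$ for every $J'\subseteq J_2$ of size $h$.
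\item[(Q3)] (Montgomery, Pokrovskiy and Sudakov~\cite{MPS}.) There is $\eta>0$ such that the following holds for $n^{-\eta}/\eta\le\eps<1$. If at most $(1-\eps)n$ colors of a properly colored $K_n$ have more than $(1-\eps)n/2$ edges, then there is a rainbow Hamiltonian cycle.
\end{enumerate}

\chapter{Cores and Absorbers}

\section{Introduction}

The example after Theorem~\ref{thm:main} shows that sums in a group can forbid a cycle. In this chapter we attach a group to an arbitrary coloring whose color classes are mostly large. We pass to a nearly complete subgraph, the \emph{core}, in which every short linear relation between edges can be realized by matchings on fresh elements. The group consists of the balanced vectors modulo the edges of the core. We then show that a small forest extends to a prescribed set of elements, provided that a certain remainder is a short signed sum of edges.

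The plan of switching, absorbing and adding up leftover elements comes from Montgomery~\cite{RBS}. Pairs with a fixed sum were used for absorption by M\"uyesser and Pokrovskiy~\cite{MP}. Lemma~\ref{lem:trade} adapts a counting argument of Janzer~\cite{Jan}, and Lemma~\ref{lem:router} is a version of the Hamilton routers of~\cite{BMMP}. The quoted matching theorems in~\cite{BMMP} leave some elements unused, so we need an absorber that works exactly.

\section{Trades and cores}

Let $\ell=\lceil\log n\rceil$. A \emph{trade} is a pair $(N,N')$ of nonempty matchings, each with at most $2\ell$ edges, that cover the same elements and have no edge in common.

\begin{lemma}\label{lem:trade}
Let $\delta\ge L^{-500}$ and $s=\delta^2n/\sqrt L$. Let $\mathcal P$ be a set of at least $\delta n^3$ pairs of distinct intersecting edges, involving at most $3n$ elements. For each $f\in\mathcal P$, let $Z_f$ be a set of at most $s$ elements.

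Then there is a trade whose edges split into pairs from $\mathcal P$, each with one edge on either side, such that for each of these pairs $f=\{e,e'\}$, the elements of the trade outside $e\cup e'$ avoid $Z_f$.
\end{lemma}
\begin{proof}
Add the five elements of $f$ to $Z_f$. Form a bipartite graph whose two classes of \emph{nodes} are copies of the set of ordered pairs of the elements involved. Write each $f\in\mathcal P$ as $e=\{x,a,b\}$, $e'=\{x,a',b'\}$, and represent it by a \emph{link} with \emph{center} $x$ from $(a,a')$ to $(b,b')$. A link at a given node is determined by any one of its three other elements, together with the position of that element. In particular, degrees are at most $3n$. There are $m\le18n^2$ nodes, and the average degree is $d\ge\delta n/9$.

Let $w_j(P,P')$ count the walks of length $j$ from $P$ to $P'$. Then $h_j=\sum w_j(P,P')^2$ counts the closed walks of length $2j$. Looking at eigenvalues, we get $h_\ell\ge d^{2\ell}$ and
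\[h_{\ell-1}\le m^{1/\ell}h_\ell^{1-1/\ell}=O(h_\ell/d^2).\]
Call a closed walk $P_0P_1\dots P_{2\ell}$ \emph{spoiled} if the center of $P_0P_1$, or an element of $P_0$, lies in $Z_f$ for a link $f$ of $P_1\dots P_{\ell+1}$. Given $P_1\dots P_{\ell+1}$, this leaves $O(\ell s)$ choices for $P_0$. Two applications of the Cauchy--Schwarz inequality bound the number of spoiled walks by
\[
O(\sqrt{\ell s})\sum_{P_1,P'}w_\ell(P_1,P')\Big(\sum_{P_0\sim P_1}w_{\ell-1}(P_0,P')^2\Big)^{1/2}
=O\big(\sqrt{\ell sn\,h_\ell h_{\ell-1}}\big)=o(h_\ell/\ell).
\]
So some closed walk has no spoiled rotation or reflection. For each of its links $f$, the set $Z_f$ avoids all other centers and all nodes except the ends of $f$. In particular, all elements on the walk are distinct.

Let $e_i,e_i'$ be the edges of the $i$th link. Put $e_i$ in $N$ and $e_i'$ in $N'$ when $i$ is odd, and do the reverse when $i$ is even. Each element is then covered once by $N$ and once by $N'$.
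\end{proof}

Let $H$ be a subgraph of $K_n$. For a vertex $x$, let $d_H(x)$ be its degree. For a color $x$, let $d_H(x)$ be twice its number of edges. Two intersecting edges $e,e'$ are \emph{$s$-linked} in $H$ if, for every set $Z$ of at most $s$ elements, $H$ has a trade $(N,N')$ with $e\in N$ and $e'\in N'$ whose elements outside $e\cup e'$ avoid $Z$.

\begin{define}[Core]
Let $L^{-150}\le\eps\le L^{-20}$. A nonempty subgraph $H$ is an \emph{$\eps$-core} if
\begin{enumerate}
\item[(C1)] every element $x$ of $H$ has $d_H(x)\ge(1-\eps)n$, and
\item[(C2)] for every edge $e$ of $H$ and every $x\in e$, at most $n/10$ other edges of $H$ through $x$ fail to be $\eps^7n$-linked to $e$.
\end{enumerate}
\end{define}

A core has $(1+O(\eps))n$ vertices and $(1+O(\eps))n$ colors.

\begin{lemma}\label{lem:core}
Every subgraph with at least $(1-3\eps^3)n^2/2$ edges and at most $(1+3\eps^3)n$ colors contains an $\eps$-core.
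\end{lemma}
\begin{proof}
As long as possible, delete an element violating (C1), with its edges, or delete an edge $e$ violating (C2). In the second case, record the pairs $f=\{e,e'\}$ that are not linked, each with a set $Z_f$ that shows this.

If there are $\eps^3n^2$ deletions of the second kind, then Lemma~\ref{lem:trade} gives a trade made of recorded pairs. All its edges were present when the first of these pairs, say $f$, was recorded. This contradicts the choice of $Z_f$.

Hence the initial deficiencies $n-d(x)$ and the losses from deletions of the second kind add up to at most $13\eps^3n^2$. Each of the first $\eps n/4$ deleted elements lost at most $\eps n/2$ through earlier deletions of elements. It therefore accounts for at least $\eps n/2$ of that sum. So at most $26\eps^2n$ elements are deleted, and a core remains.
\end{proof}

\section{The group of a core}

For the rest of the chapter, fix an $\eps$-core $H$ and put $s=\eps^7n$. Elements of $H$ are \emph{good}, and all others are \emph{bad}. In this section, all vectors are supported on good elements.

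Let $\Lambda$ be the lattice generated by the edges of $H$. Let $\|z\|$ be the least number of terms in a signed sum of edges of $H$ that equals $z$, with $\|z\|=\infty$ for $z\notin\Lambda$. Distances refer to this norm, and $z\approx z'$ means $\|z-z'\|=O(1)$. Let $\DD$ be the set of differences $y-y'$ of good vertices.

Let $A$ be the group of balanced vectors modulo $\Lambda$. Fix a good vertex $v_0$. The \emph{label} $\alpha(x)\in A$ of a good element $x$ is the class of $x-\ch(x)v_0$. We extend $\alpha$ linearly, so $\alpha(z)$ is the class of $z$ whenever $z$ is balanced.

\begin{lemma}\label{lem:translate}
Let $z$ be balanced.
\begin{enumerate}
\item If $|z|=O(1)$, then there is an injection $\tau_z$ into the good vertices, defined on all but $O(\eps n)$ good vertices, with $\tau_z(y)\approx y+z$.
\item The vector $z$ is within distance $O(|z|)$ of $\DD$.
\item The group $A$ is finite. The label of a random good vertex is within $O(\eps)$ of uniform on $A$ in total variation, and so is that of a random good color. In particular, $|A|\le(1+O(\eps))n$.
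\end{enumerate}
\end{lemma}
\begin{proof}
Replace each color in $z$ by minus the two ends of an edge of $H$ with that color. This turns $z$ into a sum of at most $|z|$ members $a-b$ of $\DD$. For $a-b$, send $y$ to the vertex $y'$ with $c(by')=c(ay)$, provided both edges are in $H$. Composing these maps proves the first part.

The first part shows that a sum of two members of $\DD$ is within $O(1)$ of $\DD$. The second part follows by induction.

So every class of $A$ meets $\DD$. By the first part, the distribution of vertex labels is within $O(\eps)$ of each of its translates, and hence of their average. The edges at $v_0$ transfer this to the colors.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $|z|=O(1)$ and $\|z\|\le m$, where $2\le m<\infty$. Then there is a sequence from $0$ to $z$ with $O(m)$ steps, each of norm $O(\log m)$, whose inner terms lie in $\DD\cap\Lambda$. Moreover, all members of $\DD\cap\Lambda$ have norm at most $n^3$.
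\end{lemma}
\begin{proof}
For each balanced $y$ of bounded $\ell_1$-norm, fix $\rho(y)\in\DD$ with $\rho(y)\approx y$, and let $\rho(0)=0$. Take a binary tree with $\Theta(m)$ leaves and depth $O(\log m)$. Given bounded balanced vectors at the leaves, give each inner node the value $\rho(y+y')$, where $y,y'$ are the values of its children.

The value of the root differs from the sum of the leaves by one error term for each inner node. This term has norm $O(1)$ and depends only on the leaves below the node. So if we change $O(1)$ leaves, and their sum changes by norm at most one, then the root moves by $O(\log m)$.

The vectors $x-\ch(x)v_0$ with $x\ne v_0$ form a basis of the balanced vectors. Start with the signed basis vectors making up $z$ on some leaves, and zero on the others. The root is then within $O(\log m)$ of $z$. For each signed edge in a shortest expression of $z$, insert its basis vectors with the opposite sign. The leaves now sum to zero, so we can erase them in canceling pairs. The successive values of the root give the sequence.

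Finally, let $m\ge2$ be the largest norm in $\DD\cap\Lambda$. After removing repetitions, the sequence has at most $n^2$ terms. So $m=O(n^2\log m)$, which gives $m\le n^3$.
\end{proof}

\begin{lemma}\label{lem:net}
There is a sequence $p_1,\dots,p_m$ in $\DD\cap\Lambda$, with $m=O(n/|A|)$ and $\|p_i-p_{i+1}\|=O(\log n)$, such that every member of $\DD\cap\Lambda$ is within $O(1)$ of some $p_i$.
\end{lemma}
\begin{proof}
Take a maximal subset $N$ of $\DD\cap\Lambda$ whose pairwise distances exceed a large constant. Some good vertex $y$ shares its label with at most $2n/|A|$ good vertices and has $\tau_p(y)$ defined for at least half of the $p\in N$. These images are distinct and have the label of $y$. Hence $|N|=O(n/|A|)$.

By Lemma~\ref{lem:chain}, steps of norm $O(\log n)$ connect $N$. Walk around a spanning tree.
\end{proof}

The norms in $\DD\cap\Lambda$ need not be small. Modulo $2$, however, they are.

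\begin{lemma}\label{lem:half}
If $z$ is balanced, $|z|=O(1)$ and $\alpha(z)\in2A$, then $\|z-2w\|=O(\log^3n)$ for some $w\in\DD$.
\end{lemma}
\begin{proof}
Choose $w\in\DD$ to minimize $m=\|z-2w\|$. Then $m=O(n^3)$. Let $M=\lceil K\log^2n\rceil$ for a large constant $K$. Cutting the sequence of Lemma~\ref{lem:chain} into blocks, we can write $z-2w=d_1+\dots+d_M$ with $|d_j|=O(1)$ and $\|d_j\|=O((m/M+1)\log n)$.

Take any $\lceil3\log_2n\rceil$ of the $d_j$. Two of their subset sums are within $O(\log n)$ of the same member of $\DD$. The sum over the symmetric difference of these two subsets is then within $O(\log n)$ of twice the sum over a part of that difference. Remove the terms in the symmetric difference, and repeat until $O(\log n)$ terms are left.

We obtain a balanced $w'$ with $|w'|=O(M)$ and
\[\|z-2w'\|=O\big(M\log n+(m/M+1)\log^2n\big).\]
Replacing $w'$ by a member of $\DD$ costs $O(M)$. So $m\le m/2+O(\log^3n)$.
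\end{proof}

\section{Selectors}

A set of elements is \emph{matchable} if it is the element set of a matching in $H$. Let $t_1,\dots,t_m$ be disjoint sets of good elements. A \emph{selector} for them is a set $I$ containing them all, such that each $I\setminus t_i$ is matchable. A \emph{receiver} is a set $J$ disjoint from them, such that each $J\cup t_i$ is matchable.

\begin{lemma}\label{lem:selector}
Suppose that $|t_i|=O(1)$ and $\sigma=m+\sum\|t_i-t_{i+1}\|\le s/\sqrt L$. Then the $t_i$ have a selector and a receiver, each of size $\tO(\sigma)$. Their elements outside the $t_i$ can be chosen to avoid any given $2s/3$ elements.
\end{lemma}
\begin{proof}
First consider two sets $t,t'$. Write $t-t'=M-M'$, where $M,M'$ are multisets of $\|t-t'\|$ edges in total. Call the elements of these edges \emph{old}.

Suppose that an old element $x$ lies in $e\in M$ and in $e'\in M'$. If $e=e'$, cancel them. Otherwise, (C2) gives an edge $e''$ through $x$ that is linked to both and has two fresh elements. Take trades $(N_1,N_1')$ and $(N_2,N_2')$ with $e\in N_1$, $e''\in N_1'\cap N_2$ and $e'\in N_2'$, all of whose other elements are fresh. Replace
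\[e\ \text{ by }\ (N_1'-e'')+(N_2'-e'),\qquad e'\ \text{ by }\ (N_1-e)+(N_2-e'').\]
This removes one copy of $x$ from each side and adds the same fresh elements once to each side.

After at most $3\|t-t'\|$ steps, no old element occurs on both sides. Then $M$ and $M'$ are matchings on $t\cup U$ and $t'\cup U$, for a set $U$ of fresh elements.

Construct disjoint sets $U_j$ in this way for all pairs $t_j,t_{j+1}$. Their union with the $t_j$ is a selector. Indeed, to leave out $t_i$, match $U_j$ with $t_j$ for $j<i$ and with $t_{j+1}$ for $j\ge i$.

For a receiver, choose fresh bounded sets $t_i^*$ such that $t_i\cup t_i^*$ is matchable. Then $t_i^*\approx-t_i$, and a selector for the $t_i^*$ that avoids the $t_i$ is a receiver for the $t_i$.
\end{proof}

\begin{lemma}\label{lem:offset}
Let $q_1,\dots,q_m$ be balanced vectors on good elements, with $|q_i|=O(1)$, $\|q_i-q_{i+1}\|=O(\log n)$ and $m\le s/L$. Then, avoiding any $s/2$ elements, there is a selector of size $\tO(m)$ for triples of colors $t_1,\dots,t_m$ with $t_i-t_1\approx q_i-q_1$.
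\end{lemma}
\begin{proof}
Fix a good color $c_0$, and let $\bar y$ be the neighbor of $y$ in that color. Choose vertices $x,y$ independently at random, and put $y'=\tau_{q_i}(y)$ and
\[t_i=\{c(v_0\bar y'),\ c(yx),\ c(v_0\bar x)\}.\]
With probability $1-o(1)$, all edges involved are in $H$ and the three colors are distinct and fresh. In that case $t_i\approx q_i+2c_0-2v_0$. Choose the triples in turn and apply Lemma~\ref{lem:selector}.
\end{proof}

\section{Joining and covering}

\begin{lemma}\label{lem:router}
Let $T$ be a set of good vertices of even size, with $4\le|T|=O(n/\sqrt L)$. Avoiding any $o(n)$ other elements, we can find a family of forests in $H$, called a \emph{router}, with the following properties. All its forests have the same $\tO(|T|)$ elements, and $T$ is the set of ends of each. If a forest has $T$ as its set of ends and avoids the other elements of the router, then it forms a single cycle with some member of the router.
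\end{lemma}
\begin{proof}
To \emph{join} two good vertices means to connect them by a path of length two in $H$ with fresh middle vertex and colors. This is always possible while only $o(n)$ elements are used.

A \emph{comparator} consists of two forests, its \emph{states}, on the same elements. Each has two paths, and they pair the same four ends differently. To build one, take a fresh trade $(N,N')$ from Lemma~\ref{lem:trade}. The graph $N\cup N'$ is a union of alternating cycles of length at least four. Join two of its vertices, add the new path to both $N$ and $N'$, and regard the resulting longer paths as single edges. Joining vertices on different cycles merges these cycles. Joining vertices at distance two on a cycle of length at least six shortens it by two. So we can reach a single 4-cycle, which is a comparator.

Take $|T|/2-1$ disjoint comparators in a row. Join an end of each to an end of the next, using every end at most once. Join the $|T|$ remaining ends to $T$.

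Given a further forest as in the statement, every choice of states gives a union of cycles, each containing a path of a comparator. Choose the states to minimize the number of cycles. The two paths of each comparator lie on the same cycle, since otherwise changing its state would merge two cycles. Consecutive comparators are joined, so there is only one cycle.
\end{proof}

\begin{lemma}\label{lem:nibble}
Suppose a properly colored graph has $N$ vertices and $N$ colors, and $d(x)\ge(1-o(1))N$ for every element $x$. Then it has a forest with $N-O(N^{0.99})$ edges.
\end{lemma}
\begin{proof}
We first find edge weights $w_e=(2+o(1))/N$ that sum to $2$ at each vertex and to $1$ at each color. Start with $w_e=2/N$, and let $r_x=o(1)$ be the amount missing at $x$. The mean $\bar r$ of $r_v$ over vertices equals the mean of $2r_c$ over colors. Add $(r_u+r_v+2r_c-2\bar r)/N$ to the weight of each edge $\{u,v,c\}$. This multiplies $\max|r_x|$ by $o(1)$. Iterating gives the weights.

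Let $k=\lceil N^{0.01}\rceil$, and give each vertex a random layer in $\mathbb Z/k\mathbb Z$. Keep each edge between consecutive layers with probability $Nw_e/3$, and direct it forwards. Regard each arc as a triple of a tail, a head and a color. By Chernoff's bound, we may assume that all degrees in this hypergraph are $(1\pm N^{-0.1})2N/(3k)$.

By (Q1), it has a matching of size $N-O(N^{0.9})$. This is a rainbow union of directed paths and cycles, and each cycle has length at least $k$. Delete one edge from each cycle.
\end{proof}

\section{A theorem on completing cycles}

\begin{thm}\label{thm:absorb}
Avoiding any set $Z$ of at most $s/2$ elements, there is a set $D$ of at most $n/L^{1000}$ good elements, called an \emph{absorber}, with the following property.

Let $F$ be a forest in $K_n$ and $P$ a set of good elements. Let $I$ be a selector for triples of colors $t_1,\dots,t_m$, or let $m=1$ and $I=t_1=\emptyset$. Let $\Omega\subseteq X$, and suppose that
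\begin{enumerate}
\item $D,F,P,I$ are disjoint, lie in $\Omega$, and have at most $n/\sqrt L$ elements in total,
\item $F$ saturates every bad element of $\Omega$, and
\item $\Omega$ has at least $n-1$ vertices, and $[\Omega]$ has charge $0$ or $2$.
\end{enumerate}
Then there is a vector $z$ with $|z|\le1000$ and $z\equiv[\Omega]-F\pmod\Lambda$ such that the following holds. If $1\le i\le m$, $\Phi\subseteq P$, $|\Phi|\le4$ and
\begin{equation}\label{eq:close}
\|z+t_i-t_1-[\Phi]\|\le\log^4n,
\end{equation}
then there is a rainbow cycle with element set $\Omega\setminus\Phi$.
\end{thm}

The proof takes up the rest of this section.

\subsection{Moves}

Fix a good color $c_1$ and a good vertex $v_1$ outside $Z$. A \emph{1-pair} is an edge of $H$ through $c_1$, with $c_1$ removed. A \emph{2-pair} is an edge of $H$ through $v_1$, with $v_1$ removed. The two elements of a pair are \emph{partners}. The absorber will be able to release such pairs.

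A \emph{move} takes as input three good vertices $x_1,x_2,x_3$ and possibly one more good element $x_4$. They need not be distinct, but none is $v_1$. For each $i$, choose a vertex $\theta_i$. Use the edge of $H$ through $x_i$ and $\theta_i$, and release the 2-pairs containing its two elements other than $x_i$. Their partners $a_i,b_i$ are left over. If $x_i$ is a vertex, we name them so that $a_i$ is a vertex and $b_i$ is a color. Otherwise both are colors.

To \emph{merge} a leftover vertex with a leftover element, use the edge of $H$ through both. Release the 1-pair containing its third element if that is a vertex, and the 2-pair if it is a color. In both cases the partner is a vertex, which is the result of the merge.

Merge $a_1$ with $b_3$, $a_2$ with $b_1$, and $a_3$ with $b_2$. If $x_4$ is present, merge the first result with $a_4$ and the second with $b_4$. The move outputs three vertices $y_1,y_2,y_3$. Its \emph{cost} is the number of 1-pairs released. This is $3$ without $x_4$ (an \emph{idle} move), $4$ if $x_4$ is a vertex, and $5$ if $x_4$ is a color.

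A \emph{closing move} is an idle move in which the third merge releases a 2-pair instead. Its output is $y_1,y_2$ and a color $c$, and its cost is $2$. We require that $y_1y_2$ is an edge of $H$, and call its color $c'$.

A move is \emph{valid} if all its edges and pairs exist, its pairs are disjoint and avoid the input, and, in a closing move, $c'$ is either equal to $c$ or outside the pairs.

For random $\theta_i$, a move is valid with probability $1-o(1)$. Indeed, the pairs depend on the parameters with indices in
\[\{i\},\quad\{1,3\},\quad\{1,2\},\quad\{2,3\},\quad\{1,3,4\},\quad\{1,2,4\}.\]
Each of their elements is an injective function of each parameter it depends on, when the others are fixed. By (C1), each step therefore fails with probability $O(\eps)$. Pairs with different index sets meet with probability $O(1/n)$. The two pairs with index set $\{i\}$ are distinct 2-pairs, because $x_i\ne v_1$, and so they are disjoint. Finally, $c'$ is injective in $\theta_2$ and in $\theta_3$, and only the pair containing $c$ depends on both.

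Each given element occurs in a pair, or as $c'$, with probability $O(1/n)$. So every input has linearly many valid moves whose pairs and colors $c'$ are disjoint from each other and from $Z\cup\{v_1,c_1\}$.

\subsection{The absorber}

Let $p=L^{-2000}$. Independently give each good element outside $Z\cup\{v_1,c_1\}$ the mark $1$, $2$ or $3$, each with probability $p$, or no mark. A $j$-pair is \emph{marked} if both its elements have mark $j$. A valid move is \emph{available} if its pairs are marked and, in a closing move, $c'=c$ or $c'$ has mark $3$.

A move involves at most 26 marks. By Chernoff's bound, we can fix the marks so that $O(pn)$ elements are marked and every input has $p^{27}n$ disjoint available moves of each applicable type. Put $k=\lfloor p^{28}n\rfloor$. We use Lemma~\ref{lem:selector} to build three disjoint structures.

The first contains the $m_1$ marked 1-pairs and is matchable after any $k$ of them are removed. Apply (Q2) with $h=m_1-k$. Identify the marked pairs with nodes of $J_2$, discard the other nodes of $J_2$, and identify $J_1$ with fresh 1-pairs. For each node of the opposite class, build a receiver for its neighbors. This is possible because any two 1-pairs have distance at most two.

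The second structure is built in the same way. It contains the marked 2-pairs and is matchable after any $2k$ of them are removed.

For the third, consider the colors of mark $3$ and the colors in marked 2-pairs. Call two of them adjacent if their distance is at most $2\log^4n$. In each component that has a color of mark $3$, fix one such color $c_*$. Build a selector for the colors of mark $3$ in the component, and a receiver for $c_*$ and the colors of mark $2$. Ordering the colors along a walk around a spanning tree shows that the total size is $\tO(pn)$.

The third structure is matchable, since the selector can release $c_*$ and the receiver can take it. It can also release any $c'$ of mark $3$ and take in any adjacent $c$ of mark $2$.

Let $D$ consist of $v_1$ and these three structures.

\subsection{Completing the cycle}

We work inside $\Omega$, which misses only $o(n)$ good elements. Saturate each element of $P\cup\{v_1\}$ by its own path of one or two edges in $H$, and take two more disjoint \emph{spare} edges. Let $T$ consist of the ends of these paths and edges, the ends of $F$, and all vertices of $I$ and $D\setminus\{v_1\}$. Its size is even, because $k$ 1-pairs and $2k$ 2-pairs contain $4k$ vertices. Take a router for $T$. Each vertex of $T$ then needs exactly one edge outside the router.

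The untouched elements of $\Omega$ are good. Comparing charges shows that their numbers of vertices and colors differ by $O(1)$. So Lemma~\ref{lem:nibble} gives a forest on them that leaves an uncovered multiset of size $O(n^{0.99})$, where a vertex counts once for each missing edge. We may assume that this multiset contains three vertices.

Starting with these three, feed in the other uncovered elements one by one as $x_4$, always using an available move with new pairs. Then make idle moves until the number $k_1$ of 1-pairs still to be released satisfies $200\le k_1\le202$. Let $k_2$ be $2k$ minus the number of 2-pairs released so far. With the current output $x_1,x_2,x_3$, put
\[z=x_1+x_2+x_3+t_1-k_1c_1-k_2v_1.\]
Modulo $\Lambda$, a 1-pair is $-c_1$ and a 2-pair is $-v_1$. All edges outside $F$ belong to $H$. Hence $z\equiv[\Omega]-F$. Comparing charges gives $|k_2|\le410$, so $|z|\le1000$.

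Now suppose that \eqref{eq:close} holds. Delete the paths saturating $\Phi$, and match $I\setminus t_i$. Feed in $t_i$ and the elements of the deleted paths outside $\Phi$. This costs at most $15+4\cdot18$. Deleting and feeding in a spare edge costs $13$. So, after using at most two spare edges and some idle moves, exactly two 1-pairs remain to be released. Make a closing move.

Let $k_2'$ be $2k$ minus the total number of 2-pairs released. Then
\[y_1+y_2+c-k_2'v_1\approx z+t_i-t_1-[\Phi].\]
The right side is balanced, so $k_2'=0$. It follows that $\|c-c'\|\le2\log^4n$. Use the edge $y_1y_2$. If $c\ne c'$, let the third structure exchange these colors. Match what is left of all three structures.

Outside the router, the vertices of $T$ now have degree one. The remaining vertices of $\Omega\setminus\Phi$ that are not in the router have degree two, and each remaining color is used once. This graph has no cycle, because every edge outside $F$ and the forest of Lemma~\ref{lem:nibble} meets $T$. The router closes it into a single cycle. This proves Theorem~\ref{thm:absorb}.\qed

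\chapter{Cycles Using Every Color}

\section{Introduction}

In this chapter the coloring is a 1-factorization and $H$ is a core. Put $\alpha(x)=0$ for bad $x$. We look for a vertex $v$ and a small forest $F$ that avoids $v$, saturates all other bad elements, and satisfies
\begin{equation}\label{eq:goal}
\alpha([X]-2v-F)=0.
\end{equation}
The term $2v$ is of no help modulo $2A$, so we solve the equation modulo $2A$ first. The starting point is that a star and a color class together cover almost every vertex twice and almost every color once. We turn this identity into a forest. After that, we deal with the possibility that no vertex has the label we need.

A \emph{pendant edge} at a bad element is an edge through it whose other two elements are good. Every bad element has at least $n/3$ pendant edges avoiding any $o(n)$ other elements.

A \emph{switch} consists of an edge $e$ and a matching $M$ with one pendant edge at each bad element of $e$. Here $M$ is empty if $e$ has no bad element. A forest will use either $e$ or $M$, and both cover the same bad elements. The \emph{value} of the switch is $\alpha(e)-\alpha(M)$.

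\section{Parity}

\begin{proposition}\label{prop:parity}
There is a set $Y_0$ of $\tO(1)$ elements and a family $\mathcal F$ of forests within $Y_0$, each saturating the bad elements of $Y_0$, with the following property. If a forest $F'$ avoids $Y_0$ and saturates all other bad elements, then $\alpha([X]-F-F')\in2A$ for some $F\in\mathcal F$.

Moreover, suppose that $|A/2A|\le2L$ and that $E^*$ is a set of at least $\sqrt n$ pendant edges at one bad vertex. Then we may require that some edge of $E^*$ belongs to all members of $\mathcal F$.
\end{proposition}

\subsection{Exact labels}

For a small set $B$ of elements, let $Q(B)$ be the subgroup generated by $2A$ and the values of the switches avoiding $B$. Start with $B=\emptyset$. For the second assertion, start instead with the bad vertex in $B$.

Take a maximal family of disjoint switches that avoid $B$ and whose values are linearly independent in $A/2A$. Let $S$ be its element set. If these values and $2A$ generate $Q(B)$, stop. Otherwise $Q(B\cup S)$ is a proper subgroup of $Q(B)$, by maximality. Replace $B$ by $B\cup S$ and repeat. We stop with $|B\cup S|=O(\log^2n)$.

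The group $G=A/Q(B)$ satisfies $2G=0$. Define $\beta\colon X\to G$ as follows. It is zero on $B$, and it is $\alpha$ on the other good elements. On any other bad element, it is $-\alpha(e)$ for a pendant edge $e$ that avoids $B$. By the definition of $Q(B)$, this is well defined, and $\beta(e)=0$ for every edge $e$ avoiding $B$.

Give each vertex of $B$ two \emph{slots} and each color of $B$ one. A \emph{solution} assigns to each slot an edge through its element, containing no other element of $B\cup S$, such that the $\beta$-values of these edges sum to $\beta(C)$.

It suffices to find a solution whose edges are pairwise disjoint outside $B$. Indeed, take its edges and the switches, and add fresh pendant edges to saturate the bad vertices among their elements. Let $\mathcal F$ consist of all settings of the switches. For $F'$ as in the proposition, $[X]-F-F'$ is supported on good elements outside $B$ and has $\beta$-value zero. Its label therefore lies in $Q(B)$, and some setting moves it into $2A$.

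Call an edge through $x\in B$ \emph{popular} at $x$ if at least $L$ edges through $x$ have the same $\beta$-value. Popular edges can be replaced greedily by fresh ones of the same value. So we need only make the unpopular edges of a solution disjoint outside $B$.

Call an element \emph{clean} if it is outside $B\cup S$ and lies in no edge with two elements of $B\cup S$. All but $\tO(1)$ elements are clean. Write $e(x,y)$ for the edge through $x$ and $y$, and put $B_V=B\cap V$. Summing $\beta$ over the edges through a clean vertex $u$, or through a clean color $c$, gives
\begin{equation}\label{eq:lines}
\sum_{x\in B}\beta(e(u,x))=\beta(V)+\beta(C),\qquad
\sum_{v\in B_V}\beta(e(c,v))=\beta(V)+\frac n2\beta(c).
\end{equation}
We call the edges in these sums the \emph{$u$-edges} and the \emph{$c$-edges}. Together they form a solution whenever $\frac n2\beta(c)=0$.

Let $a(g)$ and $b(g)$ count the vertices and the colors outside $B$ with $\beta$-label $g$. A color $c\notin B$ is a perfect matching, so $a$ is within $2|B|$ of its translate by $\beta(c)$ in $\ell_1$-norm. By Lemma~\ref{lem:translate}, such labels $\beta(c)$ cover more than half of $G$. So $a$ is within $4|B|$ of all its translates. Averaging, and then using a star to pass to $b$, we get
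\begin{equation}\label{eq:uniform}
\sum_g\big|a(g)-n/|G|\big|+\sum_g\big|b(g)-n/|G|\big|=\tO(1).
\end{equation}

\subsection{Mixing solutions}

The $u$-edges all meet at $u$, and the $c$-edges at $c$. The next lemma separates them.

\begin{lemma}\label{lem:mix}
Order the slots, and let $\RR$ be a set of solutions $(e_1,\dots,e_k)$ in which $e_1$ and $e_k$ are disjoint outside $B$. Suppose that for $1<j<k$, at most $\mu$ members of $\RR$ have a given unpopular edge $e_j$ and a given value of $\beta(e_1+\dots+e_{j-1})$. If $\mu\ge1$ and $|\RR|\ge L\mu n$, then some solution has its unpopular edges pairwise disjoint outside $B$.
\end{lemma}
\begin{proof}
Split the elements outside $B$ into two classes at random. Keep the solutions in which $e_1$ uses only the first class and $e_k$ only the second. For some split, at least $|\RR|/16$ remain. Take a uniformly random one, and let $\sigma_j=\beta(e_1+\dots+e_j)$.

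Now build a new random sequence. Having reached the partial sum $\sigma$, draw the next edge from the distribution of $e_j$ conditioned on $\sigma_{j-1}=\sigma$. By induction, each triple $(\sigma_{j-1},e_j,\sigma_j)$ has the same distribution as before. So the new sequence is a solution, and its first and last edges are disjoint outside $B$.

Let $1<j<k$ and $i<j$. Given the first $j-1$ edges, at most two choices of $e_j$ meet $e_i$ outside $B$. If $N(\sigma)$ kept solutions have $\sigma_{j-1}=\sigma$, then each unpopular choice has conditional probability at most $\mu/N(\sigma)$. Averaging over $\sigma$, the probability that $e_j$ is unpopular and meets $e_i$ outside $B$ is $O(\mu|G|/|\RR|)=O(1/L)$.

The same bound holds for $i>j$. Indeed, given the later edges, $e_j$ has its original distribution conditioned on $\sigma_j$. Since $k=\tO(1)$, a union bound finishes the proof.
\end{proof}

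\subsection{Proof of Proposition~\ref{prop:parity}}

We begin with the second assertion. Here $|G|\le2L$, so there are only $\tO(L^2)$ unpopular edges. Choose a clean end $u$ of an edge of $E^*$ and a clean color $c$ with $\beta(c)=0$, such that all $u$-edges and $c$-edges are popular. This is possible by \eqref{eq:uniform}. Keep the edge of $E^*$ and replace the others greedily.

In general, we distinguish four cases.

\medskip\noindent\emph{Case 1: $n/2$ is odd, and every vertex of $B$ has fewer than $n/L^2$ distinct $\beta$-values on its edges.}
Each such vertex has at most $n/L$ unpopular edges. So all but $o(n)$ colors $c$ are clean and have only popular $c$-edges. By \eqref{eq:uniform}, every element of $G$ equals $\beta(c)+\beta(c')$ for two such colors. By \eqref{eq:lines}, this is the total value of the $c$-edges and the $c'$-edges. Fill the color slots arbitrarily with disjoint edges, and choose $c,c'$ to complete a solution.

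\medskip\noindent\emph{Case 2: $n/2$ is odd, and some $v^*\in B_V$ has at least $n/L^2$ distinct values.}
Let $E$ be a set of at least $n/(2L^2)$ edges from $v^*$ to clean vertices, with distinct values. By \eqref{eq:uniform}, all but $\tO(1)$ labels belong to a clean color. Fix one such color for each of these labels.

For $e_1\in E$ and $uv^*\in E$, let $c$ be the fixed color with $\beta(c)=\beta(e_1)+\beta(e(u,v^*))$, if it exists. Take the $c$-edges and the $u$-edges, with $uv^*$ replaced by $e_1$. By \eqref{eq:lines}, this is a solution. Any two of $e_1,u,c$ determine the third. Discard the $\tO(n)$ solutions in which $e_1$ meets a $c$-edge outside $B$. At least $n^2/L^5$ remain.

Suppose that half of them have only popular $c$-edges. Order these as $e_1$, the other $u$-edges, the $c$-edges. A $u$-edge leaves at most two choices for $u$, and the partial sum before it then determines $e_1$. So Lemma~\ref{lem:mix} applies with $\mu=2$.

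Otherwise, for some $v'\in B_V$, the edge $e(c,v')$ is unpopular in at least $n^2/L^6$ solutions. Order these as $e_1$, the other $c$-edges, the other $u$-edges, $e(c,v')$. An inner $c$-edge and the partial sum before it determine $c$ and $e_1$. A $u$-edge leaves at most two choices for $u$. The partial sum then determines the value of the last edge, which leaves fewer than $L$ choices for $c$. So Lemma~\ref{lem:mix} applies with $\mu=2L$.

\medskip\noindent\emph{Case 3: $n/2$ is even, and some $v^*\in B_V$ has at least $n/L$ edges whose values each occur at most $n^{0.9}$ times at $v^*$.}
Take all clean $u,c$ for which $e(u,v^*)$ and $e(c,v^*)$ are two different such edges. Order each solution as $e(u,v^*)$, the other $c$-edges, the other $u$-edges, $e(c,v^*)$. There are at least $n^2/L^3$ solutions. As in Case 2, Lemma~\ref{lem:mix} applies, now with $\mu=2n^{0.9}$.

\medskip\noindent\emph{Case 4: $n/2$ is even, and Case 3 fails.}
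Let $\Gamma$ be the set of values occurring more than $n^{0.9}$ times at some vertex of $B$, so $|\Gamma|\le n^{0.11}$. Call a clean element \emph{typical} if its edges to $B_V$ are popular and have values in $\Gamma$. All but $o(n)$ elements are typical.

It suffices to show that, for most vertices $u$, the $u$-edges at the colors of $B$ have values in a fixed set of size at most $\sqrt n$. Then some typical $u$ has only popular $u$-edges, and we combine it with a typical color. So we may assume that $|G|>\sqrt n$.

For a typical color $c$, relabel each $v\in B_V$ by $\beta(e(c,v))$. The resulting count $a_c$ of the labels of all $n$ vertices is invariant under adding $\beta(c)$, and it equals $a$ outside $\Gamma$. The labels of typical colors cover all but $o(|G|)$ elements of $G$. So any two points outside $\Gamma$ are connected, through a third such point, by two of these translations. Hence $a$ is a constant $q$ outside $\Gamma$. Taking $\beta(c)\notin\Gamma+\Gamma$ gives $a_c=q$ everywhere, so $n=q|G|$.

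Let $b^+$ be $b$ with one more color of label $0$, thought of as the color of a loop. For a typical vertex $u$, relabel each $x\in B$ by $\beta(e(u,x))$. The resulting count $b_u\ge b^+$ of color labels has total $n$, and $b_u(g)=q$ whenever $g+\beta(u)\notin\Gamma$. Varying $u$ gives $b^+\le q$. So $\Gamma'=\{g:b^+(g)<q\}$ has at most $|B|$ members.

If $\beta(u)\notin\Gamma+\Gamma'$, then $b_u\ge q$ everywhere, and hence $b_u=q$. The new labels of the colors of $B$ then lie in $\Gamma'$, as required.\qed

\section{The omitted vertex}

In this section $\eps=L^{-20}$ and $|A|\ge L^{143}$. A \emph{pack} is an absorber together with a disjoint selector, obtained from Lemma~\ref{lem:offset} for the sequence of Lemma~\ref{lem:net}. A pack has at most $n/L^{142}$ elements, and it can be chosen to avoid any $O(n/L^{141})$ elements.

\begin{proposition}\label{prop:vertex}
There are a pack, a vertex $v$ and a forest $F$ with $\tO(n/L)$ edges, pairwise disjoint, such that $F$ saturates all bad elements other than $v$ and \eqref{eq:goal} holds.
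\end{proposition}

\subsection{Preliminaries}

We \emph{reserve} elements in small batches, starting with $Y_0$ from Proposition~\ref{prop:parity}. The first time that more than $n/L^{141}$ elements are reserved, we build two disjoint packs on unreserved elements and reserve them too. This increases the number of reserved elements by a factor $1+o(1)$. If this never happens, we build the packs just before saturating the remaining bad elements. The forest will avoid both packs, and $v$ automatically avoids one of them.

Put $\omega=n/|2A|\ge1-o(1)$. We need the following count. Let $Q$ be a subgroup of $2A$, fix a coset of $Q$ in $2A$, and suppose that $o(n)$ elements are reserved. Then at least
\begin{equation}\label{eq:serve}
(1-o(1))\,\omega|Q|\,n
\end{equation}
pairs $(u,c)$ of a good unreserved vertex and a good unreserved color have $-2\alpha(u)-2\alpha(c)$ in the coset. This follows from Lemma~\ref{lem:translate}: the convolution of two distributions within $o(1)$ of uniform is pointwise at least $1-o(1)$ times uniform. We say that the third element of $e(u,c)$ \emph{serves} the pair. A vertex serves at most $n$ pairs.

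\subsection{The case $|2A|\le n/L$}

If $|2A|\le100$, then each element of $2A$ equals $2\alpha(v)$ for at least $n/200$ good vertices. Saturate the bad elements outside $Y_0$ by fresh pendant edges, apply Proposition~\ref{prop:parity}, and choose $v$. So assume that $|2A|>100$, whence $|A/2A|\le n/50$.

We grow a set $W\subseteq2A$, starting with $\{0\}$. Let $Q=\{g:W+g=W\}$ be its current stabilizer, and let $r=\lceil\log_2n\rceil+2$. Suppose that some signed sum $d$ of the values of at most $r$ disjoint unreserved switches lies in $2A\setminus Q$. Then reserve these switches and replace $W$ by the larger set $W+\{0,d\}$. Starting from a suitable base setting, the reserved switches can change $\alpha(F)$ by any element of $W$.

When this is no longer possible, take a maximal family of disjoint unreserved switches whose doubled values are outside $Q$. It has fewer than $r$ members. Otherwise some nonempty subfamily has its sum in $2A$, and either this sum or the sum with one sign changed is outside $Q$. Reserve this family too.

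Now $\tO(|W|)$ elements are reserved. Every unreserved switch of value $d$ has $2d\in Q$, and has $d\in Q$ if $d\in2A$. For an unreserved vertex $v$, define $\gamma(v)=2\alpha(v)+Q$ if $v$ is good. If $v$ is bad, define $\gamma(v)=-2\alpha(e)+Q$ for any unreserved pendant edge $e$ at $v$. Such a vertex serves only pairs for the coset $\gamma(v)$.

Call a coset \emph{missing} if it is not of the form $\gamma(v)$. By \eqref{eq:serve}, the missing cosets contain $\tO(|W|/\omega)<|W|$ elements in total.

Designate one vertex for each coset that is not missing. Saturate all bad elements outside $Y_0$, using the switches in their base setting and fresh pendant edges that avoid the designated good vertices. At each designated bad vertex, choose two edges whose labels agree modulo $2A$. The sum of these two labels then lies in $-\gamma(v)$. Add a member of $\mathcal F$ so that the resulting forest has $w_0=\alpha([X]-F)\in2A$.

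The set $w_0-W$ meets the coset $\gamma(v)$ of some designated $v$. If $v$ is bad, delete its two edges. Some setting of the switches now gives \eqref{eq:goal} modulo $Q$. Since $W+Q=W$, another setting gives \eqref{eq:goal} exactly.

\subsection{The case $|2A|>n/L$}

Now $|A/2A|\le2L$. By Lemma~\ref{lem:translate}, outside any set of $O(\eps n)$ vertices we can designate a good vertex $v$ with $2\alpha(v)=g$ for all but $O(\eps n)$ elements $g\in2A$. We first dispose of two situations in which this is enough.

Call a bad vertex $x$ \emph{useful} if it has at least $n/L^{10}$ pendant edges $e=xy$ on which both $\alpha(e)$ and $\alpha(e)+2\alpha(y)$ are injective. Suppose that there is one. Let $E^*$ consist of $n/L^{12}$ of these edges with the same label modulo $2A$, and use the second assertion of Proposition~\ref{prop:parity}. Saturate the other bad elements by pendant edges, and then vary the edge $e\in E^*$. The label of $[X]-F$ is $w-\alpha(e)\in2A$ for a constant $w$. For all but $O(\eps n)$ choices, $e$ is fresh and this label has a designated vertex. That vertex is the end $y$ of $e$ for at most one choice. So we are done.

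Call a bad element \emph{rich} if its pendant edges have at least $n/L^{10}$ labels. Suppose that outside $Y_0$ there is a rich vertex, or there are two rich colors. Then two edges $e,e'$ of the forest can each vary over $n/L^{12}$ choices, whose labels are distinct but agree modulo $2A$. Fix the rest of the forest so that $\alpha([X]-F)\in2A$, and choose $e,e'$ at random. With probability $1-o(1)$, we get a forest avoiding the packs, and the label has a designated vertex. For fixed $e$, this vertex lies in $e$ for at most two choices of $e'$, and conversely. So again we are done.

If there is a single rich color outside $Y_0$, add a fixed pendant edge of that color to $Y_0$ and to the members of $\mathcal F$. We may now assume that no vertex is useful and no element outside $Y_0$ is rich.

A \emph{kit} at a bad element consists of three pendant edges with the same label. Every bad element outside $Y_0$ has a kit avoiding any $o(n)$ other elements. When we assign a kit of label $g$ to $x$, we put $\lambda(x)=-g$. On good elements and on $Y_0$, we put $\lambda=\alpha$.

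Again we grow $W\subseteq2A$ from $\{0\}$, and write $Q$ for its stabilizer. The stabilizer can only grow. There are two kinds of steps, and we take the second only when the first is impossible.
\begin{enumerate}
\item[(S1)] An unreserved bad vertex has two unreserved kits whose labels differ by $d$, with $2d\notin Q$. Assign the first kit and reserve both. Replace $W$ by $W+\{0,2d\}$ if $|A|$ is even, and by $W+\{0,d,2d\}$ if $|A|$ is odd.
\item[(S2)] There are three disjoint unreserved edges, with fresh kits at their bad elements, whose $\lambda$-values are all congruent to some $d$ modulo $Q$, with $2d\notin Q$. Assign the kits and reserve everything. Replace $W$ by $W+\{0,2d\}$.
\end{enumerate}
Call a vertex \emph{blocked} if it is in $Y_0$ or is the bad vertex of a step (S1).

Suppose that we stop and assign fresh kits to all remaining bad elements. Let $v$ be unblocked and $w\in W$. Then some forest avoiding $v$ and $Y_0$ saturates all other bad elements and has $\lambda$-value $w$. Indeed, $v$ belongs to at most one edge of each kit other than its own, and to at most one edge of each triple in (S2). Treat the steps in reverse order. An error in a step (S2) stabilizes the earlier set $W$, so the earlier steps can correct it.

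By Proposition~\ref{prop:parity}, some $F_0\in\mathcal F$ has $w_0=\lambda([X]-F_0)\in2A$. Thus we are done if
\begin{equation}\label{eq:win}
2\lambda(v)\in w_0-W\quad\text{for some unblocked vertex }v.
\end{equation}
This holds as soon as $|W|\ge L\eps n$. So assume that the process stops earlier, because no step is possible.

Each unblocked vertex now has a well defined coset $\gamma(v)=2\lambda(v)+Q$. For a bad $v$, every kit whose good elements are unreserved gives this same coset, by (S1). This includes the vertices used in (S2), since (S1) had priority. Let $h$ be the number of missing cosets, that is, those not of the form $\gamma(v)$. Then $h|Q|=O(\eps n)$.

Reserve further disjoint edges $e$, with fresh kits and $2\lambda(e)\notin Q$, until there are $L^2(h+1)$ of them or none is left. Call them \emph{extra} edges. No three of their values are congruent modulo $Q$.

If we reach $L^2(h+1)$, then at least $L(h+1)/4$ extra edges have values that agree modulo $2A$ and are distinct modulo $Q$. Choose two different ones $e,e'$ at random. With probability $1-O(1/L)$, the coset of $w_0-\lambda(e)-\lambda(e')$ is not missing, and a vertex designated for it in advance lies outside $e\cup e'$. Using $e$ and $e'$ in the forest, in place of kit edges at their bad elements, we obtain \eqref{eq:goal}. So assume that no extra edge is left.

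Consider a pair counted in \eqref{eq:serve} for a missing coset. The vertex serving it is reserved, since otherwise there would be another extra edge. An unblocked good vertex serves at most $\eps n$ such pairs, as their edges are outside $H$. An unblocked bad vertex serves at most $2n/L^{10}$, as their edges contain no kit. There are $O(|W|+L^2(h+1))$ reserved elements. If $f$ is the number of steps (S1), we get
\[(1-o(1))\,\omega h|Q|\le f+\tO(1)+o(|W|+h).\]
If $|A|$ is even, then $\omega\ge2-o(1)$ and $f\le|W|$. If $|A|$ is odd, then each step (S1) adds at least two elements to $W$ or enlarges its stabilizer, so $f\le|W|/2+O(\log n)$. In both cases
\[h|Q|\le0.6|W|+\tO(1).\]
If $h|Q|<|W|$, then \eqref{eq:win} holds. So we may assume that $|W|$ and $h$ are $\tO(1)$. We finish by finding a useful vertex.

The reserved set $Y$ now has at most $L^3$ elements. Let $G=2A/Q$, so $|G|\ge n/L^2$. For each bad element outside $Y$, define $\lambda$ from a label shared by at least 100 unreserved pendant edges. Put $\gamma=2\lambda+Q$. Since no extra edge is left, $\gamma(e)=0$ for all edges $e$ avoiding $Y$.

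Let $a(g)$ and $b(g)$ count the vertices and the colors outside $Y$ with $\gamma$-label $g$. A color $c\notin Y$ shows that $a$ is within $O(L^3)$ of $g\mapsto a(-\gamma(c)-g)$ in $\ell_1$-norm. Every translation is a product of two such reflections. So there is an integer $q\le2L^2$ with $\sum|a(g)-q|=O(L^3)$, and a star gives $\sum|b(g)-q|=O(L^3)$.

Doubling in $G$ is at most $2L$-to-one, since $|G/2G|\le|A/2A|$. Hence all but $O(L^6)$ vertices $u$ satisfy $u\notin Y$ and
\[a(\gamma(u))=q=b(-2\gamma(u)).\]
At such a vertex, the $q$ colors of label $-2\gamma(u)$ lead to $Y$ or to other vertices of label $\gamma(u)$. There are only $q-1$ of the latter. So one of these colors leads to $Y$.

Therefore some $x\in Y$ lies in at least $n/L^6$ such edges $e=xu$, with $u$ and $c(xu)$ good and with distinct $\gamma(u)$. These edges have distinct labels, so $x$ is bad. Modulo $Q$, we have $2\alpha(e)=-\gamma(u)$ and $2(\alpha(e)+2\alpha(u))=\gamma(u)$. Thus $x$ is useful, a contradiction. This proves Proposition~\ref{prop:vertex}.\qed

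\section{A theorem on 1-factorizations}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
By Lemma~\ref{lem:core}, there is an $L^{-150}$-core $H_2$, and inside it an $L^{-20}$-core $H_1$. We use subscripts for the objects attached to them. Distances in $H_2$ are at most those in $H_1$.

\medskip\noindent\emph{Case 1: $|A_1|\ge L^{143}$.}
Work in $H_1$. Take the pack, $v$ and $F$ from Proposition~\ref{prop:vertex}. Apply Theorem~\ref{thm:absorb} with $\Omega=X\setminus\{v\}$ and $P=\emptyset$. By \eqref{eq:goal}, we have $z\in\Lambda$. By Lemmas~\ref{lem:translate} and~\ref{lem:net}, $p_1-z\approx p_i$ for some $i$. Hence $z+t_i-t_1\approx0$, and there is a rainbow cycle with element set $\Omega$.

\medskip\noindent\emph{Case 2: $|A_1|<L^{143}$.}
Some vertex $u_0$ shares its $H_1$-label with at least $n/(2|A_1|)$ vertices. Cut the sequence of Lemma~\ref{lem:net} for $H_1$ into $O(L^{143}/|A_1|)$ segments of length at most $n/L^{143}$. For one segment $p_1,\dots,p_m$, there is a set $U$ of at least $n/L^{144}$ vertices $u$, each with $u-u_0\approx p_i$ for some $i$.

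Now work in $H_2$, and take $Y_0$ from Proposition~\ref{prop:parity}. For each $w\in\DD_2$, the set $\tau_w(U)$ has at least $|U|/2$ vertices. A random choice gives a set $P$ of $O(\sqrt n)$ good vertices outside $Y_0$ that meets all these sets.

Choose an absorber avoiding $Y_0\cup P$. Then apply Lemma~\ref{lem:offset} in $H_1$ to get a disjoint selector with $t_i-t_1\approx2p_i-2p_1$. Saturate the bad elements outside $Y_0$ by fresh pendant edges, and add a member of $\mathcal F$ so that $\alpha([X]-F)\in2A_2$.

Apply Theorem~\ref{thm:absorb} with $\Omega=X$. By Lemma~\ref{lem:half}, the vector $z-2u_0-2p_1$ is within $O(\log^3n)$ of $2w$ for some $w\in\DD_2$. Choose $u\in U$ with $v=\tau_w(u)\in P$, and choose $i$ with $u-u_0\approx p_i$. Then
\[\|z+t_i-t_1-2v\|=O(\log^3n).\]
So there is a rainbow cycle with element set $X\setminus\{v\}$.
\end{proof}

\chapter{Colorings with More Colors}

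\section{Introduction}

By Theorem~\ref{thm:fact}, it remains to prove Theorem~\ref{thm:main} when there are at least $n$ colors. We choose $n$ of them and try to leave out two vertices and two colors. This fails only if the two colors are forced to coincide, and in that case we find a Hamiltonian cycle.

Let $\eps_0=L^{-150}$. A color is \emph{large} if it has more than $(1-\eps_0)n/2$ edges, and \emph{small} otherwise. By (Q3), we may assume that the number $g$ of large colors exceeds $(1-\eps_0)n$.

\section{A lemma on small colors}

\begin{lemma}\label{lem:small}
If $g<n$, then there is a forest with $n-g$ edges, all of small colors.
\end{lemma}
\begin{proof}
Let $t=n-1-g$. The graph formed by the small colors has minimum degree at least $t$ and at least $t+1$ colors. Call an element \emph{heavy} if it lies in at least $4(t+1)$ edges of this graph. Call an edge of this graph \emph{light} if it has no heavy element.

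Let there be $p$ heavy colors and $h$ heavy vertices, and let $\nu$ be the size of a largest matching of light edges. If $\nu+p+2h\ge t+1$, then we find the forest greedily. We start with light edges, and add one edge for each heavy color and two for each heavy vertex, as far as needed.

So assume that $\nu+p+2h\le t$, and put $r=t-p-h$. If $r=0$, then $h=\nu=0$ and $p=t$. But some small color is then not heavy, and its edges are light. If $r\ge1$, then there are at least $rn/3$ light edges, and each meets at most $12(t+1)$ of them. Since $t=o(n)$, we get $\nu\ge2r$. Both cases are contradictory.
\end{proof}

\section{A theorem on the length of rainbow cycles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:core}, the large colors contain an $L^{-20}$-core $H$. Let $F_0$ be the forest of Lemma~\ref{lem:small}, or the empty forest if $g\ge n$. It has $O(n/L^{150})$ elements. Fix an edge $vv'$ of $H$ avoiding $F_0$, and let $c_*$ be its color.

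Let $z$ be a balanced vector on good elements with $|z|\le1000$, and put $z'=z-2v-2v'$. There is an injection $\sigma_z$, defined on all but $o(n)$ good colors, with
\[c+\sigma_z(c)\approx z'.\]
Indeed, in the notation of Lemma~\ref{lem:offset}, send $c(v_0y)$ to $c(v_0\tau_w(\bar y))$, where $w=c_0-2v_0-z'$.

Suppose that $\sigma_z$ moves fewer than $n/10$ colors. Then it fixes at least $0.8n$ colors $c$, each with $2c\approx z'$. Take one of them. Lemma~\ref{lem:translate} and the edges at $v_0$ give two fixed colors $c_1,c_2$ with $c_*-c\approx c_1-c_2$. So $2c_*\approx2c\approx z'$, and therefore $z\approx2(v+v'+c_*)\approx0$.

Otherwise there are at least $n/30$ disjoint pairs $\{c,\sigma_z(c)\}$ of distinct colors. Let $P$ consist of $v$, $v'$ and a random set of good colors outside $F_0$, each taken with probability $n^{-1/3}$. There are $n^{O(1)}$ vectors $z$. So we can fix $P$, of size $O(n^{2/3})$, to contain such a pair for every $z$ of this second kind.

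Choose an absorber $D$ avoiding $F_0\cup P$. Extend $F_0$ greedily to a forest $F$ avoiding $D\cup P$. First add one edge for each large bad color. Then saturate each bad vertex by edges with unused colors to fresh good vertices. The forest has $O(n/L^{20})$ edges.

The good colors and the colors of $F$ number at least $n$. Let $\Omega$ consist of $V$ and exactly $n$ of these colors, including those in $F$, $D$ and $P$. Theorem~\ref{thm:absorb}, with $I=\emptyset$, gives a balanced vector $z$. If $z$ is of the first kind, then $\Phi=\emptyset$ gives a rainbow Hamiltonian cycle. Otherwise, $\Phi=\{v,v',c,\sigma_z(c)\}$ gives a rainbow cycle of length $n-2$.
\end{proof}

\chapter{Conclusion}

For large $n$, a properly colored $K_n$ has a rainbow cycle that misses at most two vertices, and two cannot be replaced by one. A large 1-factorization has a cycle through all its colors.

Three things remain open. First, our proofs say nothing about small $n$. Second, we have not determined which colorings have no rainbow cycle longer than $n-2$. In particular, for odd $n$ and exactly $n$ colors we prove only the bound $n-2$. Third, the method does not settle Ryser's conjecture on Latin squares of odd order. There, no element can be left out, whereas the omitted vertex allowed us to reduce the hardest part of \eqref{eq:goal} to a question of parity.

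\backmatter
\begin{thebibliography}{99}
\bibitem{AEMM} S. Akbari, O. Etesami, H. Mahini and M. Mahmoody. On rainbow cycles in edge colored complete graphs. \emph{Australas. J. Combin.} 37 (2007), 33--42.
\bibitem{APS} N. Alon, A. Pokrovskiy and B. Sudakov. Random subgraphs of properly edge-coloured complete graphs and long rainbow cycles. \emph{Israel J. Math.} 222 (2017), 317--331.
\bibitem{And} L. D. Andersen. Hamilton circuits with many colours in properly edge-coloured complete graphs. \emph{Math. Scand.} 64 (1989), 5--14.
\bibitem{BM} J. Balogh and T. Molla. Long rainbow cycles and Hamiltonian cycles using many colors in properly edge-colored complete graphs. \emph{European J. Combin.} 79 (2019).
\bibitem{BMMP} C. Bowtell, R. Montgomery, A. M\"uyesser and A. Pokrovskiy. A proof of Andersen's rainbow path conjecture for large $n$. arXiv:2608.06369, 2026.
\bibitem{GM} A. Gy\'arf\'as and M. Mhalla. Rainbow and orthogonal paths in factorizations of $K_n$. \emph{J. Combin. Des.} 18 (2010), 167--176.
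\bibitem{GRSS} A. Gy\'arf\'as, M. Ruszink\'o, G. S\'ark\"ozy and R. Schelp. Long rainbow cycles in proper edge-colorings of complete graphs. \emph{Australas. J. Combin.} 50 (2011).
\bibitem{Jan} O. Janzer. Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles. \emph{Israel J. Math.} 253 (2023).
\bibitem{MM} M. Maamoun and H. Meyniel. On a problem of G. Hahn about coloured Hamiltonian paths in $K_{2^t}$. \emph{Discrete Math.} 51 (1984).
\bibitem{MR} M. Molloy and B. Reed. Near-optimal list colorings. \emph{Random Structures Algorithms} 17 (2000).
\bibitem{Trees} R. Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356 (2019).
\bibitem{RBS} R. Montgomery. A proof of the Ryser--Brualdi--Stein conjecture for large even $n$. arXiv:2310.19779, 2023.
\bibitem{Survey} R. Montgomery. Transversals in Latin squares. arXiv:2406.19873, 2024.
\bibitem{MPS} R. Montgomery, A. Pokrovskiy and B. Sudakov. Decompositions into spanning rainbow structures. \emph{Proc. London Math. Soc.} 119 (2019). arXiv:1805.07564.
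\bibitem{Mou} F. Mousset. \emph{Rainbow Cycles and Paths}. Bachelor thesis, ETH Z\"urich, 2011. See also H. Gebauer and F. Mousset, arXiv:1207.0840.
\bibitem{MP} A. M\"uyesser and A. Pokrovskiy. A random Hall--Paige conjecture. \emph{Invent. Math.} 240 (2025).
\end{thebibliography}

\end{document}
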